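\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[margin=1.2in]{geometry}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\colim}{\operatorname*{colim}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\begin{document}
\title{Free actions on products of odd-dimensional spheres}
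\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The rank conjecture predicts that $(\Z/p)^r$ can act freely on a product of $k$ spheres only if $r \leq k$. We prove it for spheres of odd dimensions $n_1 \leq \dots \leq n_k$ whenever $p > (n_1 + \dots + n_k)/n_1$, and for every $p > k$ if $n_k < 2n_1$. For actions that are trivial on mod $p$ cohomology the bound on $p$ does not depend on the number of spheres of lowest dimension. This gives the conjecture for such actions on $(S^m)^a \times S^n$, with $m < n$ odd, at every odd prime. The proof expresses the equivariant cochain complex as an iterated cone of $k$ self-maps.
\end{abstract}
\maketitle

\section{Introduction}

Let $p$ be a prime. The group $(\Z/p)^k$ acts freely on any product of $k$ odd-dimensional spheres, with one factor rotating each sphere. The \emph{rank conjecture} says that no larger elementary abelian $p$-group can do so:
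\begin{equation}\label{conj}
(\Z/p)^r \text{ acts freely on } X \simeq S^{n_1} \times \dots \times S^{n_k} \quad \Longrightarrow \quad r \leq k.
\end{equation}
Here $X$ is a finite CW complex. The case $k=1$ is a theorem of Smith \cite{Sm}, and the case $k=2$ is due to Heller \cite{He}.

We first recall the main results for arbitrary $k$. When the spheres all have the same dimension, \eqref{conj} was proved for homologically trivial actions by Carlsson \cite{Ca}, see also \cite{Br}, and for all actions at odd primes by Adem and Browder \cite{AB}. Okutan and Yal\c{c}{\i}n \cite{OY} treat homologically trivial actions when the dimensions are sufficiently large compared with the differences between them. The case $p=2$ follows from VandeBogert's recent proof of Carlsson's conjecture at that prime \cite{VB}. For odd $p$ and unrestricted dimensions there is the theorem of Hanke \cite{Ha}: if $p > 3 \dim X$, then $r$ is at most the number of odd $n_j$.

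Hanke's proof uses commutative cochain models from tame homotopy theory. These exist in a range of degrees determined by $p$, and so the bound on $p$ grows with the dimensions of the spheres. In this paper we restrict the number of factors in a product of cochains instead of its degree. The resulting bound depends only on the ratios of the dimensions.

Our hypothesis on $X$ is cohomological. We assume throughout that $p$ is odd and that
\begin{equation}\label{exterior}
H^*(X;\F_p) \text{ is an exterior algebra on generators of odd degrees } n_1 \leq \dots \leq n_k,
\end{equation}
with $k \geq 1$. We write $k_1, \dots, k_\ell$ for the multiplicities of the distinct degrees, starting with the lowest degree.

\begin{introthm}\label{introthm1}
Let $G = (\Z/p)^r$ and let $X$ be a finite-dimensional $G$-CW complex satisfying \eqref{exterior}. Assume one of the following.
\begin{enumerate}
\item $p > \sum_{j=1}^k \lfloor n_j/n_1 \rfloor$.
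\item $p > 2^{k-1}$.
\item $G$ acts trivially on $H^*(X;\F_p)$ and $p > 1 + \sum_{j > k_1} \lfloor n_j/n_1 \rfloor$.
\item $G$ acts trivially on $H^*(X;\F_p)$ and $p > (k_2+1) \cdots (k_\ell+1)$.
\end{enumerate}
Then some point of $X$ has a stabilizer of rank at least $r-k$. In particular, if the action is free then $r \leq k$. If it is free and $r = k$, then
\[ \dim_{\F_p} H^*(X/G;\F_p) \geq (n_1+1) \cdots (n_k+1). \]
\end{introthm}

Both inequalities for free actions are attained by the product action, whose orbit space is a product of lens spaces.

For products of odd-dimensional spheres, condition (1) replaces Hanke's bound $3\dim X$ by $(\dim X)/n_1$. It reads $p > k$ as soon as $n_k < 2n_1$. For $S^{101} \times S^{103} \times \dots \times S^{199}$, for instance, the condition $p > 22500$ becomes $p > 50$. Conditions (3) and (4) do not involve $k_1$. Thus (4) holds at every odd prime for cohomologically trivial actions on $(S^m)^a \times S^n$, for all $a$ and all odd $m < n$.

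Theorem \ref{introthm1} does not settle \eqref{conj} in full. It says nothing about even-dimensional spheres, or about odd primes below the stated bounds.

We deduce Theorem \ref{introthm1} from a description of the cochain complex of $X$. Suppose that $X$ were an equivariant iterated sphere bundle. Then each stage would be obtained from the previous one by taking the cone of multiplication by an Euler class. A general action need not preserve any such tower of bundles. Our second result shows that the tower of cones exists nevertheless.

\begin{introthm}\label{introthm2}
Let $G$ be a finite $p$-group and $X$ a $G$-CW complex satisfying \eqref{exterior} and one of the conditions (1)--(4). Then in the derived category of $\F_pG$-modules there are distinguished triangles
\[ R_{j-1}[-n_j-1] \to R_{j-1} \to R_j \to R_{j-1}[-n_j], \qquad 1 \leq j \leq k, \]
with $R_0 = \F_p$ and $R_k \cong C^*(X;\F_p)$.
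\end{introthm}

The plan of building a model one odd generator at a time comes from Sullivan's rational homotopy theory. It was applied to torus actions by Allday and Halperin \cite{AH} and to the present problem by Hanke \cite{Ha}. A range of primes given by dimension over connectivity appears in Anick's work on loop space homology \cite{An}. We attach cells to filtered $E_\infty$-algebras, a technique developed systematically in \cite{GKRW}. The passage from Theorem \ref{introthm2} to Theorem \ref{introthm1} is the familiar fact that the cone of a self-map lowers complexity by at most one; compare \cite{BC, Be}. What is new here is the choice of filtration. It allows us to build the whole exterior algebra before any Steenrod operation enters the model.

\section{Filtered complexes and cell attachments}\label{sec:cells}

In this section $G$ is any finite group. We use cohomological grading, so that $\F_p[-n]$ lies in degree $n$. All tensor products, colimits and symmetric powers are derived.

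Let $\cD = \Fun(BG, \cD(\F_p))$ be the derived $\infty$-category of $\F_pG$-modules. It is symmetric monoidal under the tensor product over $\F_p$, and its unit $\one$ is the trivial module. For $M \in \cD$ we write $H^*(M)$ for the cohomology of the underlying complex. A map in $\cD$ is an equivalence exactly when it induces an isomorphism on $H^*$. We write $\bH^i(M)$ for the hypercohomology of $G$ with coefficients in $M$, that is, for the group of homotopy classes of maps $\one[-i] \to M$. When $H^*(M)$ is bounded below there is a convergent spectral sequence
\begin{equation}\label{ss}
H^s(G; H^t(M)) \Longrightarrow \bH^{s+t}(M).
\end{equation}

By an \emph{algebra} we mean a commutative algebra object in the sense of \cite{HA}, that is, an $E_\infty$-algebra. If $X$ is a $G$-CW complex, then $R = C^*(X;\F_p)$ is an algebra in $\cD$. Here $H^*(R)$ is the cohomology ring of $X$, and $\bH^*(R)$ is the Borel cohomology $H_G^*(X;\F_p)$.

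\begin{defn}
Fix $m \geq 1$ and order $\N^m$ coordinatewise. The category of \emph{filtered complexes} is
\[ \Fil = \Fun(\N^m, \cD). \]
We write $F_vM$ for the value of $M$ at $v$, and put $F_vM = 0$ for $v \in \Z^m \smallsetminus \N^m$. We give $\Fil$ the Day convolution product \cite[\S 2.2.6]{HA}:
\begin{equation}\label{day}
F_v(M \otimes N) = \colim_{a+b \leq v} F_aM \otimes F_bN.
\end{equation}
\end{defn}

Colimits in $\Fil$ are computed at each $v$ separately, and the tensor product preserves them in each variable. For $M \in \cD$ and $w \in \N^m$, let $M(w)$ be the filtered complex whose value at $v$ is $M$ if $v \geq w$, and $0$ otherwise. The functor $M \mapsto M(w)$ is left adjoint to $F_w$, and for $N \in \Fil$ we have
\begin{equation}\label{shift}
F_v(N \otimes M(w)) \simeq F_{v-w}N \otimes M.
\end{equation}
The functor $M \mapsto M(0)$ is symmetric monoidal. In particular $\one(0)$ is the unit of $\Fil$, and an algebra $R$ in $\cD$ gives an algebra $R(0)$ in $\Fil$.

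We need two general facts about algebras in $\Fil$. The free algebra on an object $E$ is
\[ \Sym E = \bigoplus_{q \geq 0} \Sym^q E, \qquad \Sym^q E = (E^{\otimes q})_{h\Sigma_q}; \]
see \cite[\S 3.1.3]{HA}. The pushout of algebra maps $A \leftarrow S \to B$ is the relative tensor product $A \otimes_S B$. Relative tensor products, of algebras or of modules, are geometric realizations of two-sided bar constructions; see \cite[\S\S 3.2.4, 4.4.2, 4.5.2]{HA}.

\begin{defn}
A vector $v \in \N^m$ is \emph{small} if each of its coordinates is less than $p$. A filtered complex $T$ is \emph{negligible} if $F_vT \simeq 0$ for every small $v$.
\end{defn}

\begin{lem}\label{lem:negligible}
Let $S \to A$ be a map of algebras in $\Fil$. If $T$ is a negligible $S$-module, then $A \otimes_S T$ is negligible.
\end{lem}

\begin{proof}
If $v$ is small and $a + b \leq v$, then $b$ is small. By \eqref{day}, the tensor product of any object with a negligible one is therefore negligible. So each term $A \otimes S^{\otimes q} \otimes T$ of the bar construction is negligible, and hence so is its realization.
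\end{proof}

\begin{defn}\label{def:attach}
Let $A$ be an algebra in $\Fil$, let $n$ be an odd integer, and let $w \in \N^m$ be nonzero. Put $E = \one[-n-1](w)$. A map $f \colon \one[-n-1] \to F_wA$ in $\cD$ corresponds to a map $E \to A$, and hence to an algebra map $\Sym E \to A$. We set
\[ A\langle f \rangle = A \otimes_{\Sym E} \one(0), \]
where the algebra map $\Sym E \to \Sym 0 = \one(0)$ is induced by $E \to 0$.
\end{defn}

Over $\mathbb{Q}$ this construction would adjoin a single exterior generator with boundary $f$. The next result says that in small filtrations the same is true over $\F_p$.

\begin{prop}\label{prop:attach}
Keep the notation of Definition \ref{def:attach}.
\begin{enumerate}
\item For every small $v$ there is a cofiber sequence in $\cD$
\[ (F_{v-w}A)[-n-1] \to F_vA \to F_v(A\langle f \rangle). \]
\item Let $R$ be an algebra in $\cD$ and $\varphi \colon A \to R(0)$ an algebra map. Suppose that $\psi \colon \cone(f) \to R$ extends $F_w\varphi$. Then $\varphi$ extends to an algebra map $\varphi' \colon A\langle f \rangle \to R(0)$ such that $\psi$ factors through $F_w\varphi'$.
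\end{enumerate}
\end{prop}

\begin{proof}
For part (1), put $S = \Sym E$. We have $E^{\otimes q} \simeq \one[-q(n+1)](qw)$. Since $n+1$ is even, $\Sigma_q$ acts trivially on the cohomology of each $F_v(E^{\otimes q})$. If $q < p$ then the order of $\Sigma_q$ is invertible in $\F_p$, and so the canonical map $E^{\otimes q} \to \Sym^qE$ is an equivalence. It follows that the multiplication
\[ \mu_q \colon \Sym^{q-1}E \otimes E \to \Sym^q E \]
is an equivalence for $1 \leq q < p$. If $q \geq p$ then no small vector is $\geq qw$, because $w \neq 0$. In that case the source and target of $\mu_q$ are both negligible.

The sum of the $\mu_q$ is the $S$-linear map $\mu \colon S \otimes E \to S$ induced by $E \to S$. The augmentation $S \to \one(0)$ is null on $E$, so it extends to a map of $S$-modules
\[ \cone(\mu) \to \one(0). \]
As a filtered complex, the source is $\one(0) \oplus \bigoplus_{q \geq 1} \cone(\mu_q)$. The map is the identity on the first summand, and we have just seen that the other summands are negligible. So the map has negligible cone. We now apply $A \otimes_S -$. By Lemma \ref{lem:negligible}, the resulting map
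\[ \cone(A \otimes E \to A) \to A\langle f \rangle \]
is an equivalence at every small $v$. Together with \eqref{shift} this proves (1).

For part (2), the extension $\psi$ amounts to a nullhomotopy of $F_w\varphi \circ f$. By the two adjunctions, it determines commutative squares
\[
\begin{matrix} E & \longrightarrow & A \\ \downarrow & & \downarrow \\ 0 & \longrightarrow & R(0) \end{matrix}
\qquad\text{and}\qquad
\begin{matrix} \Sym E & \longrightarrow & A \\ \downarrow & & \downarrow \\ \one(0) & \longrightarrow & R(0), \end{matrix}
\]
the first of filtered complexes and the second of algebras. The second square defines the map $\varphi'$ out of the pushout. The pushout square is itself adjoint to a square of filtered complexes with corner $A\langle f \rangle$, and composing that square with $\varphi'$ gives back the first one. Thus the map $\cone(E \to A) \to R(0)$ defined by the first square factors through $\varphi'$. The value of this map at $w$ is $\psi$.
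\end{proof}

\section{The cochain complex as an iterated cone}

This section contains the proof of Theorem \ref{introthm2}. From now on $G$ is a finite $p$-group, $X$ is a $G$-CW complex satisfying \eqref{exterior}, and $R = C^*(X;\F_p)$. We write $[j] = \{1, \dots, j\}$ and $H = H^*(R)$.

\begin{lem}\label{lem:generators}
There are exterior generators $e_1, \dots, e_k$ of $H$, with $e_j$ of degree $n_j$, such that for all $g \in G$ the element $ge_j - e_j$ lies in the subalgebra generated by $e_1, \dots, e_{j-1}$.
\end{lem}

\begin{proof}
Each graded piece of $H^{>0}/(H^{>0})^2$ is a finite-dimensional $\F_pG$-module. Since $G$ is a $p$-group, each piece has a basis in which $G$ acts by unipotent upper triangular matrices. List these bases in order of increasing degree and lift them to homogeneous elements $e_1, \dots, e_k$. These generate $H$. They have odd degrees and $p$ is odd, so they square to zero. As $\dim H = 2^k$, they are exterior generators. Finally, $ge_j - e_j$ is a linear combination of earlier generators and of decomposable elements of degree $n_j$. The latter involve only generators of degree less than $n_j$.
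\end{proof}

Fix such generators. For $I \subseteq [k]$ let $e_I$ be the product of the $e_i$ with $i \in I$, in increasing order, and let $n_I$ be its degree. The $e_I$ form a basis of $H$. Given vectors $w_1, \dots, w_k$, we likewise put $w_I = \sum_{i \in I} w_i$.

\begin{defn}\label{def:weights}
A \emph{system of weights} is a sequence of nonzero vectors $w_1, \dots, w_k \in \N^m$, for some $m$, with the following property. For every $j$ and every $I \subseteq [j-1]$, we have $w_I \leq w_j$ whenever
\begin{enumerate}
\item[(a)] $n_I < n_j$, or
\item[(b)] $n_I = n_j$ and $G$ acts nontrivially on $H$.
\end{enumerate}
Its \emph{total weight} is $w_{[k]} = w_1 + \dots + w_k$.
\end{defn}

\begin{lem}\label{lem:weights}
Under any of the conditions (1)--(4) of Theorem \ref{introthm1} there is a system of weights whose total weight is small.
\end{lem}

\begin{proof}
For (1), take $m=1$ and $w_j = \lfloor n_j/n_1 \rfloor$. If $n_I \leq n_j$ then $w_I \leq \lfloor n_I/n_1 \rfloor \leq w_j$.

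For (2), take $m=1$, $w_1 = 1$ and $w_j = 2^{j-2}$ for $j \geq 2$. Then $w_j = w_{[j-1]}$ for $j \geq 2$, and the total weight is $2^{k-1}$.

For (3) and (4) only case (a) of the definition has to be considered. Take $m = k_1$, let $w_1, \dots, w_{k_1}$ be the standard basis of $\N^m$, and let $u = (1, \dots, 1)$ be their sum. When $j \leq k_1$, the only set with $n_I < n_j$ is the empty set, so there is nothing to check.

In case (3), put $w_j = \lfloor n_j/n_1 \rfloor u$ for $j > k_1$. Then $w_i \leq \lfloor n_i/n_1 \rfloor u$ for every $i$. Hence $w_I \leq w_j$ if $j > k_1$ and $n_I < n_j$. The total weight is $(1 + \sum_{j>k_1} \lfloor n_j/n_1 \rfloor)u$.

In case (4), define $w_j$ for $j > k_1$ to be the sum of all $w_i$ with $n_i < n_j$. The required inequalities are then clear. Including the $k_a$ generators of the $a$th degree, for $a \geq 2$, multiplies the sum of the weights so far by $k_a + 1$. So the total weight is $(k_2+1)\cdots(k_\ell+1)u$.
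\end{proof}

The subalgebra of $H$ generated by $e_1, \dots, e_j$ need not come from an algebra in $\cD$. The following statement is a substitute for such an algebra.

\begin{prop}\label{prop:model}
Let $w_1, \dots, w_k$ be a system of weights whose total weight is small. For $0 \leq j \leq k$ there are algebras $A_j$ in $\Fil$ and algebra maps $\varphi_j \colon A_j \to R(0)$, with $A_0 = \one(0)$, such that the following hold for every small $v$.
\begin{enumerate}
\item The map $H^*(F_vA_j) \to H$ is injective. Its image is spanned by the $e_I$ with $I \subseteq [j]$ and $w_I \leq v$.
\item If $j \geq 1$, there is a cofiber sequence in $\cD$
\[ (F_{v-w_j}A_{j-1})[-n_j-1] \to F_vA_{j-1} \to F_vA_j. \]
\end{enumerate}
\end{prop}

\begin{proof}
For $j = 0$ take $\varphi_0$ to be the unit map. Let $j \geq 1$ and assume that $A_{j-1}$ and $\varphi_{j-1}$ have been constructed. Write $A = A_{j-1}$, $n = n_j$ and $w = w_j$. The vector $w$ is small, since it is bounded by the total weight. Put
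\[ C = \cone(F_wA \to R). \]
By (1) for $j-1$ we have $H^*(C) = H/V$ as a $G$-module, where $V$ is spanned by the $e_I$ with $I \subseteq [j-1]$ and $w_I \leq w$.

We first show that $e_j$ defines a map $\one[-n] \to C$ in $\cD$. If $n_I < n$ then $I \subseteq [j-1]$, and $e_I \in V$ by Definition \ref{def:weights}(a). Hence $H^i(C) = 0$ for $i < n$, and \eqref{ss} gives
\[ \bH^n(C) = H^n(C)^G. \]
It remains to see that the class of $e_j$ in $H^n(C)$ is invariant. This is clear if $G$ acts trivially on $H$. Otherwise, Lemma \ref{lem:generators} shows that $ge_j - e_j$ is a linear combination of monomials $e_I$ with $I \subseteq [j-1]$ and $n_I = n$. These lie in $V$ by Definition \ref{def:weights}(b). So there is a map $\gamma \colon \one[-n] \to C$ that picks out the class of $e_j$ on underlying cohomology.

Let $Z$ be the homotopy pullback of $R \to C$ along $\gamma$, and let $\psi \colon Z \to R$ be the projection. There is a cofiber sequence $F_wA \to Z \to \one[-n]$. Thus $Z = \cone(f)$ for a map
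\[ f \colon \one[-n-1] \to F_wA, \]
and $\psi$ extends $F_w\varphi_{j-1}$. The cone of $\psi$ is the cone of $\gamma$, and $e_j$ maps to zero in its cohomology. Therefore $e_j$ lies in the image of $H^*(\psi)$.

Set $A_j = A\langle f \rangle$, and let $\varphi_j$ be the extension of $\varphi_{j-1}$ given by Proposition \ref{prop:attach}(2). Statement (2) is then Proposition \ref{prop:attach}(1).

To prove (1), let $V_v \subseteq H$ be the image of $H^*(F_vA_j)$. These subspaces increase with $v$. Since $\varphi_j$ is an algebra map, they satisfy $1 \in V_0$ and $V_v \cdot V_{v'} \subseteq V_{v+v'}$. For $i < j$ we have $e_i \in V_{w_i}$, because $\varphi_j$ extends $\varphi_{j-1}$. We also have $e_j \in V_{w_j}$, because $\psi$ factors through $F_w\varphi_j$. Hence $V_v$ contains every $e_I$ with $I \subseteq [j]$ and $w_I \leq v$. On the other hand, for small $v$, statement (2) and the induction hypothesis give
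\begin{align*}
\dim H^*(F_vA_j) &\leq \dim H^*(F_vA) + \dim H^*(F_{v-w}A) \\
&= \#\{ I \subseteq [j-1] : w_I \leq v \} + \#\{ I \subseteq [j-1] : w_I + w_j \leq v \} \\
&= \#\{ I \subseteq [j] : w_I \leq v \}.
\end{align*}
The $e_I$ are linearly independent. So those with $I \subseteq [j]$ and $w_I \leq v$ form a basis of $V_v$, and $H^*(F_vA_j) \to V_v$ is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{introthm2}]
By Lemma \ref{lem:weights} there is a system of weights whose total weight $d = w_{[k]}$ is small. Take the algebras $A_j$ of Proposition \ref{prop:model} and set
\[ R_j = F_dA_j. \]
Then $R_0 = \one$. Since $w_I \leq d$ for every $I \subseteq [k]$, part (1) of that proposition shows that $R_k \to R$ is an equivalence.

Let $1 \leq j \leq k$. Every $I \subseteq [j-1]$ satisfies $w_I \leq d - w_j$. By part (1) again, the cohomologies of $F_{d-w_j}A_{j-1}$ and of $F_dA_{j-1}$ map isomorphically onto the same subspace of $H$. So the structure map
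\[ F_{d-w_j}A_{j-1} \to F_dA_{j-1} = R_{j-1} \]
is an equivalence. Part (2) with $v = d$ now gives the required triangle.
\end{proof}

\begin{rem}
The bound on $p$ is needed because of Proposition \ref{prop:attach}(1). From filtration $pw$ on, $\Sym^pE$ contributes the homology of $\Sigma_p$, and $A\langle f \rangle$ acquires classes corresponding to Steenrod operations on the new generator. These classes may well have cohomological degree less than $n_k$. They are kept out of the complexes $R_j$ by their filtration, and no condition on their degrees is required.
\end{rem}

\section{Growth of equivariant cohomology}

We now turn to Theorem \ref{introthm1}. Let $M \in \cD$ be such that $H^*(M)$ is finite-dimensional and lies in nonnegative degrees. By \eqref{ss}, each $\bH^i(M)$ is finite-dimensional, and it vanishes for $i < 0$. We put
\[ P_M(t) = \sum_{i \geq 0} \dim_{\F_p} \bH^i(M) \, t^i. \]
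The symbol $\preceq$ denotes coefficientwise inequality of power series.

\begin{prop}\label{prop:growth}
Under the hypotheses of Theorem \ref{introthm2},
\[ P_{\one}(t) \preceq \frac{P_R(t)}{(1-t^{n_1+1}) \cdots (1-t^{n_k+1})}. \]
\end{prop}

\begin{proof}
The triangles of Theorem \ref{introthm2} show inductively that each $H^*(R_j)$ is finite-dimensional and lies in nonnegative degrees. They also give exact sequences
\[ \bH^{i-n_j-1}(R_{j-1}) \to \bH^i(R_{j-1}) \to \bH^i(R_j). \]
By induction on $i$ we obtain
\[ \dim \bH^i(R_{j-1}) \leq \sum_{q \geq 0} \dim \bH^{i - q(n_j+1)}(R_j). \]
In other words, $P_{R_{j-1}}(t) \preceq P_{R_j}(t)/(1-t^{n_j+1})$. Combining these inequalities for $j = 1, \dots, k$ proves the claim.
\end{proof}

For actions that are not free we use the following theorem of Quillen.

\begin{thm}[{\cite[Theorem 7.7]{Qu}}]\label{thm:quillen}
Let $G$ be a finite group and $X$ a nonempty finite-dimensional $G$-CW complex with $H^*(X;\F_p)$ finite-dimensional. The Poincar\'e series of $H_G^*(X;\F_p)$ is a rational function, convergent for $|t|<1$. The order of its pole at $t=1$ is the largest rank of an elementary abelian $p$-subgroup of $G$ that fixes a point of $X$.
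\end{thm}

\begin{proof}[Proof of Theorem \ref{introthm1}]
For $G = (\Z/p)^r$ we have $P_{\one}(t) = (1-t)^{-r}$. Proposition \ref{prop:growth} therefore gives, for real $t$ with $0 < t < 1$,
\begin{equation}\label{final}
P_R(t) \geq (1-t)^{k-r} \prod_{j=1}^k (1 + t + \dots + t^{n_j}).
\end{equation}
The left side is the Poincar\'e series of $H_G^*(X;\F_p)$. If $r > k$, it has a pole of order at least $r-k$ at $t=1$. By Theorem \ref{thm:quillen}, some subgroup of rank at least $r-k$ then fixes a point. This proves the first assertion, which is vacuous when $r \leq k$. It also shows that a free action has $r \leq k$.

If the action is free, then $H_G^*(X;\F_p) = H^*(X/G;\F_p)$. As $X/G$ is finite-dimensional, $P_R(t)$ is a polynomial. When $r = k$, letting $t \to 1$ in \eqref{final} gives the last assertion.
\end{proof}

Since only the cohomology ring of $X$ was used, the theorem also applies to spaces that are not products of spheres.

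\begin{ex}
Let $X$ be the Stiefel manifold of orthonormal $k$-frames in $\C^N$. Its cohomology is exterior on generators of degrees $2(N-k)+1, 2(N-k)+3, \dots, 2N-1$. If $N \geq 2k-1$ then $n_k < 2n_1$. The diagonal torus of $U(k)$ acts freely on $X$. Hence, for $N \geq 2k-1$ and every odd prime $p > k$, the largest $r$ such that $(\Z/p)^r$ acts freely on a finite complex homotopy equivalent to $X$ is exactly $k$.
\end{ex}

\end{document}
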